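\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cerc}{\mathbb{S}^1}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\amin}{\underline{a}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\title{On the squeezing of Lagrangian product tori in $\cc^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, in every dimension, the balls and the cubes of $\cc^n$ into which a given Lagrangian product torus can be sent by a Hamiltonian diffeomorphism. For $n=2$ this is due to Hind and Opshtein (see~\cite{HO}). It follows that, for all $n\geq2$ and $1\leq x\leq2$, the polydisc $P(1,\ldots,1,x)$ embeds symplectically in no ball smaller than the one which contains it.
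\footnotetext{MSC classification: 53D12, 53D05, 53D37.}
\end{abstract}

\section*{Introduction}

A homothety makes any Lagrangian torus of $\cc^n$ as small as one likes, but it changes the areas of the discs which the torus bounds. When only Hamiltonian diffeomorphisms are allowed, the smallest possible size becomes an invariant, and it is hard to compute even for the simplest tori.

Recall that the product torus of areas $\ba=(a_1,\ldots,a_n)$ is
$$T(\ba)=\cerc(a_1)\times\cdots\times\cerc(a_n)\subset\cc^n,$$
where $\cerc(a)=\{\pi|z|^2=a\}$. We say that it can be \emph{squeezed} into an open set $U$ if a compactly supported Hamiltonian diffeomorphism of $\cc^n$ sends it into~$U$. The set of those $\ba$ for which this is possible is the Hamiltonian version of Eliashberg's shape invariant of $U$ (see~\cite{El}). The first sets to consider are the ball $B^{2n}(R)=\{\pi|z|^2<R\}$ and the cube $P(R,\ldots,R)$, where $P(R_1,\ldots,R_n)$ is the polydisc $\prod B^2(R_i)$.

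Recall also the classification of Chekanov~(\cite[Theorem A]{Che}). Let $\amin$ be the smallest of the $a_i$, and let $\Gamma(\ba)$ be the subgroup of $\rr$ generated by the $a_i-\amin$. Two product tori are Hamiltonian isotopic exactly when they have the same $\amin$, attained the same number of times, and the same group~$\Gamma(\ba)$. We denote by $c(\ba)$ the positive generator of $\Gamma(\ba)$ if this group is infinite cyclic, and we set $c(\ba)=0$ otherwise.

In $\cc^2$, the squeezing problem was solved for balls and polydiscs by Hind and Opshtein~(\cite{HO}). Hind and Zhang~(\cite{HZ}) went on to ellipsoids, and Hind and Kerman~(\cite{HK}) have recently treated a large class of toric domains. Their obstructions rest on the theory of holomorphic curves in dimension four.

Much less is known for $n\geq3$. The capacities of Ekeland and Hofer~(\cite{EH}) show that $T(\ba)$ can be squeezed into $B^{2n}(R)$ only if $R>n\amin$. Cieliebak and Mohnke~(\cite{CM}) proved a bound of this kind for arbitrary Lagrangian tori, which Brendel, Chass\'e and Leclercq~(\cite{BCL}) use to study the shape of projective spaces. Together with Chekanov's classification, the bound $n\amin$ settles the problem when $c(\ba)=0$. To our knowledge, the case $c(\ba)>0$ has remained open for $n\geq3$. It includes all the non-monotone product tori with rational areas, and all those with exactly two distinct areas.

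Our result covers balls, cubes and the products of balls in between.

\begin{thmintro}
Let $n=n_1+\cdots+n_r\geq2$, with all $n_i\geq1$, and let $s>-\amin$. The torus $T(\ba)$ can be squeezed into
$$D(s)=B^{2n_1}(n_1\amin+s)\times\cdots\times B^{2n_r}(n_r\amin+s)$$
if and only if $s>\min(\amin,c(\ba))$. In particular, it can be squeezed into
\begin{itemize}
\item the ball $B^{2n}(R)$ if and only if $R>n\amin+\min(\amin,c(\ba))$,
\item the cube $P(R,\ldots,R)$ if and only if $R>\amin+\min(\amin,c(\ba))$.
\end{itemize}
\end{thmintro}

For example, the critical ball for $T(1,\frac32,\frac32)$ has capacity $\frac72$. The Ekeland--Hofer bound is $3$, and no product torus Hamiltonian isotopic to this one fits in $B^6(4)$. Polydiscs with unequal sides are not treated here as targets, but as sources they are covered by the following consequence.

\begin{corintro}
Let $n\geq2$ and $1\leq x\leq2$. The polydisc $P(1,\ldots,1,x)\subset\cc^n$ embeds symplectically in $B^{2n}(R)$ if and only if $R\geq n-1+x$, and in $P(R,\ldots,R)$ if and only if $R\geq x$.
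\end{corintro}

For $n=2$ this is known from the work of Hind and Lisi~(\cite{HL}) and Hutchings~(\cite{Hut}).

The construction follows the method by which Gadbled~(\cite{Gad}) identified different descriptions of exotic tori: write a torus as the orbit of a plane curve under a Hamiltonian action, move the curve, and pass from one action to another by a conjugation. We use it to show that a product torus with $c(\ba)>0$ is Hamiltonian isotopic to the product of a single larger circle with a monotone torus, in general an exotic one. The circle can then be folded as in~\cite{HO}.

For the obstruction, we compactify $D(s)$ into a product of projective spaces and consider the constant terms of the powers of the disc potential. For monotone tori, these periods were studied by Tonkonog~(\cite{Ton}). Our tori are not monotone and may bound discs of negative Maslov index, so we define the periods through the $A_\infty$-algebra of Fukaya~(\cite{Fuk10}), whose construction by Kuranishi structures we take as given. If the torus fitted in too small a domain, its periods would be those of a Laurent polynomial with one variable missing. The monodromy theorem forbids this.

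Section~\ref{sec:constr} contains the constructions in $\cc^n$. In Section~\ref{sec:periods} we define the periods and explain how to compute them. Section~\ref{sec:proj} applies this to products of projective spaces and ends the proofs.

\section{The constructions in $\cc^n$}
\label{sec:constr}

We rescale so that $\amin=1$, and we write $\approx$ for Hamiltonian isotopy. All our isotopies are obtained from the following fact.

\begin{lem}[See {\cite[Section 6.1]{Pol}}]
\label{lem:exact}
A smooth family of closed embedded Lagrangian submanifolds of $\cc^n$ along which the class of the Liouville form is constant is induced by a compactly supported Hamiltonian isotopy.
\end{lem}

\subsection{The tori of Chekanov}

Let $p\geq2$. On $\cc^p$ we use the coordinates $\rho_i=\pi|z_i|^2$ and $\varphi_i=\frac1{2\pi}\arg z_i\in\rr/\zz$. On the open set $V=\{z_1\cdots z_p\notin[0,+\infty)\}$, put
$$y_i=\rho_i-\rho_p\quad(i<p),\qquad\rho=\rho_p,\qquad\psi=\varphi_1+\cdots+\varphi_p\in(0,1).$$
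The Liouville form $\sum\rho_i\,d\varphi_i$ becomes $\sum_{i<p}y_i\,d\varphi_i+\rho\,d\psi$. Thus $V$ is the part of $T^\ast T^{p-1}\times\rr\times(0,1)$ where $\rho>\max(0,-y_1,\ldots,-y_{p-1})$, and $y$ is the moment map of the diagonal torus of $SU(p)$.

For a given $y$, take an embedded closed curve $\gamma$ enclosing area $A$ in the corresponding half-strip of the $(\rho,\psi)$-plane. Its orbit is the Lagrangian torus
$$\Theta(y,A)=\{y\}\times T^{p-1}\times\gamma.$$
By Lemma~\ref{lem:exact}, its Hamiltonian isotopy class does not depend on $\gamma$. For $y=0$, this is the exotic monotone torus of Chekanov, in the form given in~\cite{EP} and~\cite{CS10}. For any $b>1$, taking $\gamma$ in $(0,b)\times(0,1)$ gives
\begin{equation}
\label{eq:small}
\Theta(0,1)\subset P(b,\ldots,b).
\end{equation}

\subsection{Their relation with the product tori}

\begin{prop}
\label{prop:split}
Assume that $c=c(\ba)>0$ and let $b>1$. There is a Lagrangian torus $K\subset P(b,\ldots,b)\subset\cc^{n-1}$ such that $T(\ba)\approx K\times\cerc(1+c)$.
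\end{prop}

The proof combines two lemmata. The first one is well known (for $p=2$ it goes back to~\cite{Che}).

\begin{lem}
\label{lem:offwall}
If all the $y_i$ are positive, then
$$\Theta(y,A)\approx T(A+y_1,\ldots,A+y_{p-1},A).$$
\end{lem}

\begin{proof}
The level $y$ of the moment map in $\cc^p$ is parametrised by $(\varphi_1,\ldots,\varphi_{p-1},\zeta)\in T^{p-1}\times\cc$, with
$$z_i=\sqrt{|\zeta|^2+y_i/\pi}\;e^{2\pi\sqrt{-1}\,\varphi_i}\quad(i<p),\qquad z_p=\zeta\,e^{-2\pi\sqrt{-1}\,(\varphi_1+\cdots+\varphi_{p-1})}.$$
Here $(\rho,\psi)$ are the action-angle coordinates of $\zeta$. Move $\gamma$ to the circle $\cerc(A)$ in the $\zeta$-plane through embedded curves enclosing area $A$, and apply Lemma~\ref{lem:exact} to their orbits.
\end{proof}

The second lemma uses an extra circle to move the level $y$. We write $\un=(1,\ldots,1)$.

\begin{lem}
\label{lem:conj}
For $0<A<B$, we have
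$$\Theta(0,A)\times\cerc(B)\approx\Theta((B-A)\un,A)\times\cerc(B).$$
\end{lem}

\begin{proof}
We work first in $T^\ast T^{p-1}\times\cc^2$, with the tori
$$[y;A,B]=\{y\}\times T^{p-1}\times\cerc(A)\times\cerc(B).$$
The symplectomorphism
$$\Psi(y,\varphi,w,z)=\left(y+\pi|w|^2\un,\ \varphi,\ e^{-2\pi\sqrt{-1}\,(\varphi_1+\cdots+\varphi_{p-1})}w,\ z\right)$$
conjugates the torus actions with moment maps $y+\pi|w|^2\un$ and $y$. It sends $[y;A,B]$ to $[y+A\un;A,B]$.

Let $U_t$ be a path in $SU(2)$ from the identity to the matrix $(w,z)\mapsto(-z,w)$. The Hamiltonian isotopy $\Psi U_t\Psi^{-1}$ takes $[0;A,B]$ to $[(B-A)\un;B,A]$. The isotopy $U_t$ takes the latter to $[(B-A)\un;A,B]$.

During these two isotopies, the torus stays in a region $\{|y_i|<Y,\ \pi|w|^2<Y\}$ for some $Y$. Embed the disc $B^2(Y)$ in the half-strip $\{\rho>Y\}\times(0,1)$, preserving area. This embeds the region symplectically in $V\times\cc$, and $[y;A,B]$ becomes $\Theta(y,A)\times\cerc(B)$. It remains to cut off the Hamiltonians.
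\end{proof}

The isotopy $\Psi U_t\Psi^{-1}$ is a symmetric probe in the sense of~\cite{ABM} and~\cite{Bre}. See also~\cite[Lemma 4.1]{CS16}.

\medskip
\noindent\emph{Proof of Proposition~\ref{prop:split}.} Let $m$ be the number of $a_i$ equal to $1$, and let $p=n-m\geq1$. By Chekanov's classification, $T(\ba)\approx\cerc(1)^m\times\cerc(1+c)^p$. If $p=1$, take $K=\cerc(1)^{n-1}$. Otherwise, Lemmata~\ref{lem:offwall} and~\ref{lem:conj} give
$$T(\ba)\approx\cerc(1)^{m-1}\times\Theta(c\un,1)\times\cerc(1+c)\approx\cerc(1)^{m-1}\times\Theta(0,1)\times\cerc(1+c),$$
and we conclude with~(\ref{eq:small}). \hfill\qedsymbol

\subsection{The folding of Hind and Opshtein}

For $K=\cerc(1)$, the next statement is the constructive part of~\cite{HO}. We need it for any $K$, so we give a proof.

\begin{prop}
\label{prop:fold}
Let $x\geq2$, let $\delta>0$ be small, and put $b=1+\delta$. Let $K\subset P(b,\ldots,b)\subset\cc^{n-1}$ be a Lagrangian torus. Then $K\times\cerc(x)$ can be squeezed into
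$$B^2(b)^{n-2}\times\left(B^4(3+C\delta)\cap P(2+C\delta,2+C\delta)\right),$$
where $C$ is a universal constant.
\end{prop}

\begin{proof}
We shall apply area-preserving diffeomorphisms to the last two factors. On compact sets, these are Hamiltonian. So we may use coordinates $(p,q)$ and $(u,v)$ on these factors, with Liouville form $p\,dq-v\,du$, such that $(p,q)\in(0,b)\times(0,1)$ on $K$.

Put $w=b+3\delta$ and consider in the $(u,v)$-plane the rectangles
\begin{gather*}
R_1=[-w,-\delta]\times[0,1],\qquad R_2=[\delta,w]\times[0,1],\\
Q=(-w-\delta,w+\delta)\times(-\delta,1+\delta).
\end{gather*}
Choose a function $\chi:\rr\to[0,b]$ with $|\chi'|\leq1$ and support in $(-w,w)$. We take it equal to $b$ near $[-\delta,\delta]$, non-decreasing for $u<0$ and non-increasing for $u>0$. The map
$$S_\chi(p,q,u,v)=(p+\chi(u),\ q,\ u,\ v-\chi'(u)q)$$
changes the Liouville form by $d(\chi(u)q)$. Let $\sigma$ be the graph of a smooth function $[-w,w]\to[0,1]$ equal to $1$ for $u\leq-\delta$ and to $0$ for $u\geq\delta$. For an embedded arc $\alpha$ which closes $\sigma$ smoothly, set
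$$L(\alpha)=S_\chi(K\times\sigma)\cup(K\times\alpha).$$
The first piece lies over $R_1\cup R_2$, except where $|u|<\delta$. There its fibre is the translate of $K$ by $b$ in the direction $p$, which is disjoint from $K$. Hence $L(\alpha)$ is an embedded Lagrangian torus as soon as $\alpha$ meets $R_1\cup R_2$ only at its ends, even if $\alpha$ crosses $\sigma$. Its Liouville class depends on $\alpha$ only through $\int_\alpha v\,du$.

Choose a family of arcs $\alpha_t$ whose interiors avoid $[-w,w]\times[0,1]$ and pass above this rectangle, such that $\sigma\cup\alpha_0$ encloses area $x$ and $\alpha_1\subset Q$. Scaling $\chi$ down to $0$ shows that $L(\alpha_0)\approx K\times\cerc(x)$.

Now let $f$ be a function with compact support in $Q$, equal to $1$ near $R_1$ and to $0$ near $R_2$. Its Hamiltonian flow fixes a neighbourhood of $R_1\cup R_2$. By Stokes' formula, it changes the integral of $v\,du$ along an arc from $R_2$ to $R_1$ at the constant rate $\pm1$. Applying this flow to $\alpha_t$ for a suitable time, depending smoothly on $t$, we get arcs $\tilde\alpha_t$ along which the integral is independent of $t$, with $\tilde\alpha_0=\alpha_0$ and $\tilde\alpha_1\subset Q$. By Lemma~\ref{lem:exact}, $K\times\cerc(x)\approx L(\tilde\alpha_1)$.

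On this last torus, we have $(u,v)\in Q$ and $(p,q)\in(0,b+\chi(u))\times(0,1)$. There are area-preserving diffeomorphisms of the two planes which send, for all $0\leq t\leq3$, the rectangle $[0,t]\times[0,1]$ into $B^2(t+\delta)$ and the rectangle $[-t,t]\times[-\delta,1+\delta]$ into $B^2(2t(1+2\delta)+\delta)$. To get them, surround the rectangles by a foliation by closed convex curves and take action-angle coordinates (see~\cite[Section 3.1]{Sch}). After applying them,
$$\pi|z_{n-1}|^2\leq b+\chi(u)+\delta,\qquad\pi|z_n|^2\leq2|u|(1+2\delta)+\delta.$$
Since $\chi(u)\leq\max(0,w-|u|)$ and $|u|\leq w+\delta$, each of these is $\leq2+O(\delta)$ and their sum is $\leq3+O(\delta)$.
\end{proof}

\begin{prop}
\label{prop:if}
If $s>\min(1,c(\ba))$, then $T(\ba)$ can be squeezed into~$D(s)$.
\end{prop}

\begin{proof}
If $\Gamma(\ba)=0$, the torus already lies in $D(s)$. If $\Gamma(\ba)$ has rank at least two, Euclid's algorithm provides a basis of arbitrarily small positive numbers. By Chekanov's classification, $T(\ba)$ is then Hamiltonian isotopic to product tori with all areas arbitrarily close to $1$.

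For $0<c(\ba)\leq1$, apply Proposition~\ref{prop:split} with $b$ close to $1$. For $c(\ba)>1$, apply Proposition~\ref{prop:fold} as well. If some $n_i$ is at least $2$, permute the coordinates so that the last two belong to the $i$-th ball, and use the bound $B^4(3+C\delta)$. Otherwise, use the bound $P(2+C\delta,2+C\delta)$.
\end{proof}

\section{The periods of a Lagrangian torus}
\label{sec:periods}

In this section, vector spaces are real, gradings are cohomological, and the Koszul sign rule is understood.

\subsection{The Chern character of a curved $A_\infty$-algebra}

For a complex $(B,d)$, let
$$C(B)=\prod_{k\geq0}\Hom(B[1]^{\otimes k},B[1]),\qquad Z(B)=\bigoplus_{l\geq1}\left(B[1]^{\otimes l}\right)_{\zz/l}.$$
The space $C(B)$ is a graded Lie algebra for the Gerstenhaber bracket. The space $Z(B)$ is spanned by cyclic words $x_1\ldots x_l$, to which we give the degree $\sum|x_i|-(l-1)$. An element $\xi=(\xi_k)$ of $C(B)$ acts on $Z(B)$ by the operator $\cL_\xi$ which applies $\xi_k$ in all possible ways to $k$ cyclically consecutive letters. For $k=0$, this means inserting $\xi_0$ in a gap. The map $\xi\mapsto\cL_\xi$ is a representation.

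A \emph{curved $A_\infty$-structure} on $B$ is an element $M\in C(B)$ of degree one such that $[d+M,d+M]=0$. Note that $d$ is not counted in $M_1$. The operator $\cL_{d+M}$ is then a differential on $Z(B)$. The curvature $M_0$ is an element of degree two of $B$, and an associative product corresponds to $M_2(x,y)=(-1)^{|x|}xy$.

A planar rooted tree defines an element of $B$: put $M_k$ at each vertex with $k$ incoming edges, hence $M_0$ at each leaf. The next lemma provides a substitute for the trace of $M_0^q$. It can be seen as an algebraic counterpart of Kontsevich's combinatorial cotangent line classes~(\cite{Kon}).

\begin{lem}
\label{lem:ch}
For each $q\geq1$, there is a finite linear combination $\ch_q$ of cyclic words in planar rooted trees such that:
\begin{itemize}
\item for every curved $A_\infty$-structure $M$, its value $\ch_q(M)$ is a cycle of degree $2q$ in $Z(B)$;
\item the coefficients of the one-letter words involving only $M_0$ and $M_2$ add up to $1$.
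\end{itemize}
\end{lem}

\begin{proof}
Let $\cC$ be the span of the planar rooted trees, a tree with $v$ vertices having degree $v+1$. Grafting defines operations $M_k$ on $\cC$. The equation $[d+M,d+M]=0$ defines $d$ on $\cC$ recursively, and $d^2=0$ by the Jacobi identity. This makes $\cC$ the initial curved $A_\infty$-algebra, so it is enough to find a suitable cycle in $Z(\cC)$. This complex has finite dimension in each degree.

Let $\bar\cC$ be the quotient of $\cC$ in which $M_k=0$ for $k\geq3$ and $M_2$ is associative. These relations are stable under $d$. As an associative algebra without unit, $\bar\cC$ is free: it is generated by $M_0$ and by the $M_1(x)$, where $x$ runs through a basis of $\bar\cC$. The $A_\infty$-relations say that $d+M_1$ is a derivation of $\bar\cC$ which kills $M_0$ and whose square is inner. Keeping only the one-letter words therefore defines a surjective chain map
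$$Z(\cC)\longrightarrow\left(\bar\cC/[\bar\cC,\bar\cC],\ d+M_1\right).$$

We claim that it is a quasi-isomorphism. Filter both sides by twice the number of vertices $M_0$ plus the number of vertices $M_1$. On the associated graded complexes, the differential of the target vanishes, and that of the source involves only the $M_k$ with $k\geq2$. Cut the trees at their vertices $M_0$ and $M_1$. This shows that the associated graded complex of $\cC$ is a sum of tensor products of cellular complexes of associahedra. These polytopes are contractible, so its projection to $\bar\cC$ is a quasi-isomorphism. Filtering by the number of letters, we get the same for $Z(\cC)\to Z(\bar\cC)$. Finally, the associated graded complex of $Z(\bar\cC)$ is the Connes complex of a free algebra, whose cohomology in characteristic zero is $\bar\cC/[\bar\cC,\bar\cC]$ (see~\cite[Section 3.1]{Lod}). This proves the claim.

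The cycle $M_0^q$ of the target thus lifts to a cycle $\ch_q$. The one-letter words of degree $2q$ involving only $M_0$ and $M_2$ are exactly the words sent to $M_0^q$, which gives the second property.
\end{proof}

\subsection{The periods come from classes of Maslov index two}

Let $L\simeq\rr^n/\zz^n$ be a Lagrangian torus in a closed symplectic manifold $(X,\omega)$, and let $\mu$ be its Maslov class, which takes even values. Let $A$ be the de Rham algebra of $L$, let $m_2\in C(A)$ be its product, and let $\theta_1,\ldots,\theta_n$ be the coordinate $1$-forms. We view the $\theta_i$ as elements of $C(A)$ of arity zero and degree zero. We write $\int$ for the linear form on $Z(A)$ which integrates the one-letter words over $L$ and kills the longer ones.

Fix $E>0$ and a submonoid $S\subset H_2(X,L;\zz)$. We assume that the non-zero elements of $S$ have positive area, and that only finitely many of them have area below any given bound. Set
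$$\Lambda=\rr[S]/\left(z^\gamma:\omega(\gamma)\geq E\right),\qquad\cK=\Lambda[\eta_1,\ldots,\eta_n],$$
where $z^\gamma$ has degree $\mu(\gamma)$ and the $\eta_i$ are anticommuting variables of degree one. The algebra $\cK$ has finite dimension, and we give it the differential
$$d_\cK z^\gamma=\sum_i\langle\partial\gamma,\theta_i\rangle\,\eta_iz^\gamma,\qquad d_\cK\eta_i=0.$$
Put $\kappa=\sum\eta_i\theta_i\in\cK\otimes C(A)$.

We call \emph{pair} the data of
\begin{itemize}
\item a curved $A_\infty$-structure $M=\sum z^\gamma M^\gamma\in\cK\otimes C(A)$ on the complex $\cK\otimes A$, with $M^0=m_2+\kappa$;
\item a $\cK$-linear chain map $\tau=\sum z^\gamma\tau^\gamma:\cK\otimes Z(A)\to\cK$ of degree $-n$, with $\tau^0=\int$.
\end{itemize}
Here $M^\gamma$ and $\tau^\gamma$ may depend on the $\eta_i$. The \emph{classes} of $M$, or of $\tau$, are the $\gamma\neq0$ whose component is not zero.

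Let $\beta\in S$ be such that $\partial\beta=0$, $\mu(\beta)\geq0$ and $\omega(\beta)<E$, and put $q=n+\mu(\beta)/2$. The \emph{period} $\Pi_\beta(M,\tau)$ is the coefficient of $z^\beta\eta_1\cdots\eta_n$ in $\tau(\ch_q(M))$.

As $\partial\beta=0$, this coefficient vanishes on the image of $d_\cK$. The periods are therefore unchanged when $\tau$ is replaced by a homotopic map. They also agree at the two ends of a \emph{path of pairs}, by which we mean the same data with $\cK$ replaced by $\cK\otimes\Omega^\ast([0,1])$. Indeed, $\tau(\ch_q(M))$ is then a closed element of this algebra, so its restrictions to $0$ and $1$ are cohomologous in $\cK$.

Below, $[z^\beta]$ denotes the coefficient of $z^\beta$, and $\epsilon_q=\pm q!/(q-n)!$ is a constant which depends only on $n$ and $q$.

\begin{prop}
\label{prop:reduce}
Let $S'\subset S$ be a submonoid, and let $j,h:H_2(X,L;\zz)\to\zz$ be homomorphisms with $h\geq0$ on $S'$. Assume that for every non-zero $\gamma\in S'$:
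\begin{itemize}
\item[(i)] if $\mu(\gamma)\leq0$, then $j(\gamma)>0$;
\item[(ii)] if $\mu(\gamma)=2$ and $h(\gamma)>0$, then $j(\gamma)\geq0$.
\end{itemize}
Let $(M,\tau)$ be a pair whose classes lie in $S'$, and assume that $j\geq0$ on the classes of $M$ with $h=0$. Then there is a real linear combination $W$ of the $z^\gamma$ with $\gamma\in S'$, $\mu(\gamma)=2$ and $j(\gamma)=0$, such that
$$\Pi_\beta(M,\tau)=\epsilon_q\,[z^\beta]\,W^{\mu(\beta)/2}\qquad\text{whenever }j(\beta)=0.$$
\end{prop}

We prove first a special case, and then two vanishing results which reduce the proposition to it.

\begin{lem}
\label{lem:compute}
Let $j:H_2(X,L;\zz)\to\zz$ be a homomorphism, possibly zero. Assume that every class of $M$ or $\tau$ satisfies either $j>0$, or $j=0$ and $\mu\geq2$. For $\mu(\gamma)=2$ and $j(\gamma)=0$, let $w_\gamma$ be the part of $M^\gamma_0$ free of the $\eta_i$. Then $w_\gamma$ is a constant function, and the formula of Proposition~\ref{prop:reduce} holds with $W=\sum w_\gamma z^\gamma$.
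\end{lem}

\begin{proof}
For degree reasons, $w_\gamma$ is a function on $L$. The class $\gamma$ is not a sum of two classes of $M$, so the $A_\infty$-relation gives $dw_\gamma=0$.

Only classes with $j=0$ can contribute to $\Pi_\beta$. Call \emph{defect} of an element of $\cK\otimes A$ its degree as a form on $L$ minus its degree in the $\eta_i$. The part of $M^\gamma_k$ of degree $e$ in the $\eta_i$ changes the defect by $2-k-2e-\mu(\gamma)$. This number is zero for $m_2$, for $\kappa$ and for the $w_\gamma$. It is negative for all the other parts with $j(\gamma)=0$. So all the letters which occur have defect at most zero.

On the other hand, suppose that the part of $\tau^\gamma$ of degree $e$ in the $\eta_i$ sends a word of length $l$ to a non-zero multiple of $\eta_1\cdots\eta_n$. The letters of this word then have total form degree $n+\mu(\gamma)+e+l-1$ and total degree $n-e$ in the $\eta_i$. Their total defect is thus $\mu(\gamma)+2e+l-1\geq0$.

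It follows that only $\tau^0=\int$ contributes, and only on trees built from $m_2$ and $W+\kappa$. By Lemma~\ref{lem:ch}, the period is the coefficient of $z^\beta\eta_1\cdots\eta_n$ in $\int(W+\kappa)^q$. We conclude with $\kappa^n=\pm n!\,\eta_1\cdots\eta_n\theta_1\cdots\theta_n$.
\end{proof}

\begin{lem}
\label{lem:vanish}
For the differentials induced by $d+m_2$, the cohomology of $C(A)$ vanishes in degrees less than $-1$, and that of $Z(A)$ vanishes in degrees greater than $n$.
\end{lem}

\begin{proof}
These complexes compute the Hochschild cohomology of $A$, shifted by one, and its cyclic homology. Both are invariant under quasi-isomorphisms, so we may replace $A$ by the exterior algebra on the $\theta_i$. By the Koszul resolution, the Hochschild cohomology and homology of this algebra are its tensor products with a power series ring and a polynomial ring on generators of degree zero. They lie in degrees $0,\ldots,n$. The cyclic homology is computed from copies of the Hochschild homology shifted down by $0,2,4,\ldots$ (see~\cite[Section 2.1]{Lod}), so it lies in degrees at most $n$.
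\end{proof}

This is the reason why discs of large Maslov index carry no information on a torus. A similar observation underlies Fukaya's approach to Audin's conjecture~(\cite{Fuk06}).

\medskip
\noindent\emph{Proof of Proposition~\ref{prop:reduce}.} We first remove the classes with $j<0$ from $M$. Let $\gamma$ be one of least area. By assumption $h(\gamma)>0$, so that $\mu(\gamma)\geq4$ by (i) and~(ii). If $\gamma$ were a sum of two classes of $M$, one of them would have $j<0$ and smaller area. The $A_\infty$-relation in the class $\gamma$ therefore says that $z^\gamma M^\gamma$ is closed for
$$\partial=d_\cK+[d+m_2+\kappa,\cdot\,].$$
Up to terms which raise the degree in the $\eta_i$, this is the differential of $C(A)$. The coefficients of $M^\gamma$ lie in $C(A)$ in degrees at most $1-\mu(\gamma)\leq-3$. By Lemma~\ref{lem:vanish} and induction on the degree in the $\eta_i$, we get $z^\gamma M^\gamma=\partial\xi$, for some $\xi=z^\gamma\xi^\gamma$ of total degree zero.

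The element $\xi$ is nilpotent. Apply $\exp(t\operatorname{ad}\xi)$ to $d_{[0,1]}+d_\cK+d+M$, and replace $\tau$ by $\tau\circ\exp(-t\cL_\xi)$. This gives a path of pairs, polynomial in $t$. At $t=1$, the component $M^\gamma$ has disappeared, and the pair has changed only in classes of $\gamma+S'$. These classes have $h>0$, and apart from $\gamma$ they have larger area. The assumptions therefore still hold. After finitely many steps, all the classes of $M$ have $j\geq0$.

Next, let $\gamma$ be a class of $\tau$ with $j<0$ and of least area. By (i), $\mu(\gamma)\geq2$. As above, $z^\gamma\tau^\gamma$ is closed for the differential induced by $d_\cK+d+m_2+\kappa$. Its coefficients are linear forms on $Z(A)$ supported in degrees at least $n+\mu(\gamma)>n$. So it is exact, by Lemma~\ref{lem:vanish}. We can thus remove $\tau^\gamma$ by a homotopy which changes $\tau$ only in classes of $\gamma+S'$. This process also stops.

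The periods have not changed, and all the classes now have $j\geq0$. By (i), those with $j=0$ have $\mu\geq2$, and Lemma~\ref{lem:compute} applies. \hfill\qedsymbol

\subsection{The algebra of Fukaya}

Let $\fh\subset\Lambda\otimes C(A)$ be the set of the $\sum z^\gamma\xi^\gamma$ such that, for all $\gamma$ and $i$,
\begin{equation}
\label{eq:h}
\textstyle\int\circ\,\cL_{\xi^\gamma}=0\qquad\text{and}\qquad[\xi^\gamma,\theta_i]=\langle\partial\gamma,\theta_i\rangle\,\xi^\gamma.
\end{equation}
It is a graded Lie subalgebra, and it contains $d$ and $m_2$. We call \emph{isotopy} a family $(\fm_t,\fc_t)_{t\in[0,1]}$ of elements of $\fh$, of degrees one and zero, such that $\fm_t^0=m_2$, $\fc_t^0=0$ and
$$[d+\fm_t,d+\fm_t]=0,\qquad\frac{d}{dt}\fm_t=[\fc_t,d+\fm_t].$$
The components are required to be continuous multilinear maps, depending smoothly on $t$.

\begin{thm}[Fukaya {\cite[Theorems 7.1 and 11.1, Section 13]{Fuk10}}]
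\label{thm:fukaya}
Fix an orientation and a spin structure on $L$, and a smooth path $J_t$ of compatible almost complex structures on $X$. Let $S$ be generated by the classes of the $J_t$-holomorphic discs and spheres, for all $t$. For every $E$, the moduli spaces of stable discs define an isotopy $(\fm_t,\fc_t)$. For $t=0$ or $1$, the classes of $\fm_t$ are sums of classes of $J_t$-holomorphic discs and spheres, and the part of arity zero of $\fm_t^\gamma$ is the push-forward of $1$ by the evaluation map of the moduli space of $J_t$-holomorphic stable discs of class $\gamma$ with one boundary marked point.
\end{thm}

In the language of~\cite{Fuk10}, this is a cyclic unital pseudo-isotopy modulo $T^E$, compatible with the forgetful maps. Our signs are those of~\cite{ST} and~\cite{Yuan}. For $\gamma\neq0$ and $k\geq1$, cyclic symmetry and unitality give
$$\int_L\xi^\gamma_k(x_1,\ldots,x_k)=\pm\int_L\xi^\gamma_k(1,x_1,\ldots,x_{k-1})\wedge x_k=0,$$
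which implies the first condition in~(\ref{eq:h}). The second condition is the divisor axiom (see also~\cite[Section 6.3]{Yuan}).

\begin{lem}
\label{lem:isotopy}
For any isotopy, $(\fm_t+\kappa,\int)$ is a pair whose periods do not depend on $t$.
\end{lem}

\begin{proof}
The second condition in~(\ref{eq:h}) says that $d_\cK\xi+[\kappa,\xi]=0$ for all $\xi\in\fh$. Moreover $[\kappa,\kappa]=0$. Hence $\fm_t+\kappa-dt\,\fc_t$ is a curved $A_\infty$-structure on $\cK\otimes\Omega^\ast([0,1]\times L)$. The operator $\cL_\kappa$ lengthens words, so $\int\circ\,\cL_\kappa=0$. With the first condition in~(\ref{eq:h}), this shows that integration over $L$ is a chain map with values in $\cK\otimes\Omega^\ast([0,1])$. We have obtained a path of pairs.
\end{proof}

\section{In a product of projective spaces}
\label{sec:proj}

\subsection{The number of variables of a Laurent polynomial}

The periods that we shall meet are those of the next lemma. This way of bounding a number of variables is familiar from the study of diagonals of rational functions.

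\begin{lem}
\label{lem:laurent}
Let $N\geq3$, and let $g$ be a complex Laurent polynomial in $v$ variables. If the constant term of $g^\nu$ is $(\nu N)!/(\nu!)^N$ for every $\nu\geq0$, then $v\geq N-1$.
\end{lem}

\begin{proof}
The generating series of these numbers is the hypergeometric function
$$F(t)={}_{N-1}F_{N-2}\left(\tfrac1N,\ldots,\tfrac{N-1}N;1,\ldots,1;N^Nt\right).$$
The space $\mathcal V$ of local solutions of its equation has dimension $N-1\geq2$. The monodromy representation on $\mathcal V$ is irreducible, and the monodromy around $t=0$ is unipotent with a single Jordan block (see~\cite[Section 3]{BH}). In particular $F$ is not rational, so $g$ is not constant.

Let $G=(\cc^\ast)^v$ and $Y_t=\{tg=1\}\subset G$. For $t$ outside a finite set, the $Y_t$ are smooth and the pairs $(G,Y_t)$ form a locally trivial family. For $t$ small,
$$F(t)=\frac1{(2\pi\sqrt{-1})^v}\int_{|x_1|=\cdots=|x_v|=1}\frac1{1-tg}\,\frac{dx_1}{x_1}\cdots\frac{dx_v}{x_v}.$$
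Continuation along a loop changes the cycle of integration by an element of the kernel of $H_v(G\setminus Y_t)\to H_v(G)$. By the Gysin sequence, this kernel is the image of $H_{v-1}(Y_t)$ under the tube map, which commutes with the monodromy. The differences between $F$ and its continuations span a non-zero invariant subspace of $\mathcal V$, hence all of $\mathcal V$. So $\mathcal V$ is a subquotient of the monodromy representation $H_{v-1}(Y_t;\cc)$.

We now use the local monodromy theorem, for smooth algebraic families which need not be proper~(\cite[Theorem 14.1]{Katz}). It says that a local monodromy $T$ on the cohomology of degree $i$ satisfies $(T^m-1)^{i+1}=0$ for some $m\geq1$. With $i=v-1$, it shows that the Jordan block of $\mathcal V$ has size at most $v$.
\end{proof}

\subsection{The constructions are optimal}

\begin{thm}
\label{thm:obstruction}
Assume that $\amin=1$ and $c=c(\ba)>0$. If $T(\ba)$ can be squeezed into $D(s)$, then $s\geq\min(1,c)$.
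\end{thm}

\begin{proof}
Suppose that $s<\min(1,c)$, and that a compactly supported Hamiltonian isotopy $\phi_t$ takes $T(\ba)$ to a torus $L\subset D(s)$.

\medskip
\noindent\emph{The compactification.} Choose $R>n+1$ so large that $\prod B^{2n_i}(R)$ contains $T(\ba)$ and the support of the isotopy. Let $(X,\omega)$ be the product of the $\cc\mathbb{P}^{n_i}$, with lines $\ell_i$ of area $R$. This product of balls is the complement in $X$ of the divisors at infinity $H_1,\ldots,H_r$. Let $h_i$ be the intersection number with $H_i$, and let $h=\sum h_i$.

Let $J_0$ be the standard complex structure of $X$, and let $J_t=(\phi_t)_\ast J_0$. We take for $S$ the monoid of Theorem~\ref{thm:fukaya}. All the $J_t$ are standard near the $H_i$, so $h_i\geq0$ on $S$.

The group $H_2(X,L;\zz)$ is free of rank $N=n+r$. A basis consists of the $\ell_i$ and of the images $e_1,\ldots,e_n$ under $\phi_1$ of the coordinate discs of $T(\ba)$. Define a non-zero homomorphism $j$ to $\zz$ by
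$$j(e_i)=(a_i-1)/c,\qquad j(\ell_i)=0.$$

The inclusion $L\subset D(s)$ enters through a second symplectic form. On $B^{2n_i}(R)$, write the symplectic form as $d(\rho\alpha)$, where $\rho=\pi|z|^2$ and $\alpha$ is the connection form of the Hopf fibration. Replace it by $d(\chi_i(\rho)\alpha)$, where $\chi_i:[0,R]\to[0,n_i+s]$ is a diffeomorphism equal to the identity on $[0,n_i+s-\varepsilon]$. This form extends to $\cc\mathbb{P}^{n_i}$. It tames $J_0$, because $J_0$ preserves $\ker d\rho\cap\ker\alpha$ and the complex radial direction, and because $\chi_i$ and $\chi_i'$ are positive for $\rho>0$.

For $\varepsilon$ small, the sum $\omega'$ of these forms equals $\omega$ on a convex set containing~$L$. Hence $\omega'(e_i)=a_i$ and $\omega'(\ell_i)=n_i+s$. On $H_2(X,L;\zz)$, we get
\begin{equation}
\label{eq:area}
\omega'=\tfrac12\mu-(1-s)h+cj,\qquad\omega=\omega'+\sum_i(R-n_i-s)h_i.
\end{equation}

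Let $S'\subset S$ be generated by the classes of the $J_0$-holomorphic discs and spheres and by the elements of $S$ with $h=0$. The area $\omega'$ is positive on the non-zero elements of $S'$. Since $s<1$, formula~(\ref{eq:area}) gives condition~(i) of Proposition~\ref{prop:reduce}. It also gives condition~(ii), for a class with $\mu=2$, $h\geq1$ and $j\leq-1$ would have $\omega'\leq s-c<0$.

Note moreover that the set
$$\mathcal B=\{\gamma\in S'\mid\mu(\gamma)=2,\ j(\gamma)=0\}$$
is finite. Indeed, (\ref{eq:area}) gives $h<1/(1-s)$ on $\mathcal B$, so $\omega$ is bounded on it.

\medskip
\noindent\emph{The periods for $J_1$.} Put $\ell=\ell_1+\cdots+\ell_r$, so that $\partial\ell=0$, $j(\ell)=0$ and $\mu(\ell)=2N$. Fix $\nu_0\geq1$ and $E>\omega(\nu_0\ell)$, and let $(\fm_t,\fc_t)$ be given by Theorem~\ref{thm:fukaya}.

The map $\phi_1$ identifies $(X,L,J_1)$ with a toric fibre and the standard complex structure. The holomorphic discs are then known, by Cho and Oh~(\cite{CO}). There are $N$ classes $b_1,\ldots,b_N$ of Maslov index two, which form a basis of $H_2(X,L;\zz)$ and add up to $\ell$. The class of every holomorphic disc or sphere is a sum of these. The discs of class $b_i$ are regular, and their evaluation map is a diffeomorphism onto $L$. Finally, the $b_i$ with $h=0$ are $e_1,\ldots,e_n$.

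Lemma~\ref{lem:compute}, with the zero homomorphism, thus applies to $\fm_1$, with the polynomial $\sum\pm z^{b_i}$. Let $\sigma$ be the product of these $N$ signs, which does not depend on $E$. For $\nu\leq\nu_0$ and $q=n+\nu N$, we obtain
\begin{equation}
\label{eq:period}
\Pi_{\nu\ell}\left(\fm_1+\kappa,\textstyle\int\right)=\epsilon_q\,\sigma^\nu\,\frac{(\nu N)!}{(\nu!)^N}.
\end{equation}

\medskip
\noindent\emph{The periods for $J_0$.} The classes of $\fm_0$ lie in $S'$, but some of them may have $h=0$ and $j<0$. To remove those, let $\tilde\fc_t$ be the part of $\fc_t$ with $h=0$, and solve
$$\tilde\fm_t=\fm_0+\int_0^t[\tilde\fc_u,d+\tilde\fm_u]\,du$$
by induction on the area. The solution stays in $\fh$. The bracket $[d+\tilde\fm_t,d+\tilde\fm_t]$ satisfies a linear differential equation and vanishes at $t=0$, so it is zero. Thus $(\tilde\fm_t,\tilde\fc_t)$ is an isotopy, and its classes lie in $S'$.

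Since $h\geq0$ on $S$, the parts of $\tilde\fm_t$ and of $\fm_t$ with $h=0$ solve the same equation with the same initial value. They are therefore equal. In particular, the classes of $\tilde\fm_1$ with $h=0$ are sums of the $e_i$, and they have $j\geq0$.

Proposition~\ref{prop:reduce} now applies to $(\tilde\fm_1+\kappa,\int)$. By Lemma~\ref{lem:isotopy}, the structures $\tilde\fm_1$, $\fm_0$ and $\fm_1$ have the same periods. Comparing with~(\ref{eq:period}), we find $W=\sum_{\gamma\in\mathcal B}w_\gamma z^\gamma$ such that
\begin{equation}
\label{eq:final}
[z^{\nu\ell}]\,W^{\nu N}=\sigma^\nu\,\frac{(\nu N)!}{(\nu!)^N}
\end{equation}
for all $\nu\leq\nu_0$.

\medskip
\noindent\emph{The contradiction.} The polynomial $W$ may depend on $\nu_0$, but the finite set $\mathcal B$ does not. The conditions~(\ref{eq:final}) are algebraic equations in the $w_\gamma$, and any finite number of them have a common solution. By Hilbert's basis theorem, some $W$ satisfies all of them.

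Put $g=\sigma z^{-\ell}W^N$. The constant term of $g^\nu$ is $(\nu N)!/(\nu!)^N$ for every $\nu$. The exponents of $g$ lie in the lattice $\{\mu=0,\ j=0\}$. This lattice has rank $N-2$, because $j\neq0$, $j(\ell)=0$ and $\mu(\ell)\neq0$. This contradicts Lemma~\ref{lem:laurent}.
\end{proof}

\noindent\emph{Proof of the Theorem.} The condition is sufficient by Proposition~\ref{prop:if}. Conversely, assume that $T(\ba)$ can be squeezed into $D(s)$. By compactness, it can be squeezed into $D(s')$ for some $s'<s$. If $c(\ba)>0$, Theorem~\ref{thm:obstruction} gives $s>s'\geq\min(\amin,c(\ba))$.

If $c(\ba)=0$, we must show that $s>0$. Otherwise $s'<0$, and the same diffeomorphism squeezes $T(\ba')$ into $\prod B^{2n_i}(n_i\amin')$ for every $\ba'$ close enough to $\ba$. Take $\ba'$ with rational coordinates, not all equal. Then $c(\ba')>0$, and this contradicts Theorem~\ref{thm:obstruction}. \hfill\qedsymbol

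\medskip
\noindent\emph{Proof of the Corollary.} The inclusions give the existence. Conversely, take a symplectic embedding of $P(1,\ldots,1,x)$ and a number $0<\lambda<1$. On the closure of $P(\lambda,\ldots,\lambda,\lambda x)$, the embedding agrees with a compactly supported Hamiltonian diffeomorphism of $\cc^n$, by the extension after restriction principle (see~\cite{Sch}). This diffeomorphism squeezes the torus $T(\lambda,\ldots,\lambda,\lambda x)$, for which $c=\lambda(x-1)\leq\lambda$. The Theorem gives $R>\lambda(n-1+x)$ for the ball and $R>\lambda x$ for the cube. Let $\lambda$ tend to $1$. \hfill\qedsymbol

\end{document}
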